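# The sharp Borell lemma for symmetric and for centered log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $1-\mu(tK)\le(1-\mu(K))^t$ for every even log-concave probability measure $\mu$, every symmetric closed convex set $K$ and every $t\ge1$. The exponent is optimal and replaces the exponent $(t+1)/2$ of Lovász and Simonovits. As a consequence we find the best constants in the Kahane–Khinchine inequality for symmetric log-concave vectors, for all norms and all moments of order greater than $-1$. We also prove sharp, dimension-free versions for non-symmetric convex sets, and extend the dilation inequalities to $s$-concave measures. The main tool is a Brunn–Minkowski inequality outside a convex obstacle.

## 1. Introduction

For $a,b>0$, $0<\lambda<1$ and real $s\le1$, put
$$M_s^\lambda(a,b)=(\lambda a^s+(1-\lambda)b^s)^{1/s},\qquad M_0^\lambda(a,b)=a^\lambda b^{1-\lambda}.$$
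A locally finite Borel measure $\mu$ on $\mathbb R^n$ is *$s$-concave* if
$$\mu(\lambda A+(1-\lambda)B)\ge M_s^\lambda(\mu(A),\mu(B)) \tag{1}$$
for all $\lambda\in(0,1)$ and all compact $A,B$ of positive measure. By exhaustion, (1) then holds for $\sigma$-compact sets of finite positive measure. The case $s=0$ is log-concavity. Lebesgue measure and uniform measures on convex bodies are $1/n$-concave.

A set is *symmetric* if $K=-K$. A probability measure is *centered* if its barycenter is $0$. For a random variable $R\ge0$ we write $\|R\|_p=(\mathbb ER^p)^{1/p}$ and $\|R\|_0=\exp\mathbb E\log R$.

### 1.1 The problem and the best previous results

Borell's lemma [5] says that the measure outside the dilates of a symmetric convex set decays exponentially. Lovász and Simonovits [16] proved it in the form
$$1-\mu(tK)\le(1-\mu(K))^{(t+1)/2},\qquad t\ge1, \tag{2}$$
for every log-concave probability measure $\mu$ and symmetric convex $K$. Guédon [11] extended this to $s\ge0$: if $t>1$ and $\mu(tK)<1$, then
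$$1-\mu(K)\ge M_s^{2/(t+1)}\bigl(1-\mu(tK),1\bigr). \tag{3}$$
Extensions to Borel sets and to negative $s$ are due to Nazarov–Sodin–Volberg [21], Bobkov–Nazarov [4] and Fradelizi [9].

These inequalities are sharp, but their extremal measures are one-sided. This leaves the following problem.

> What is the sharp form of Borell's lemma when the measure is also symmetric? What are the best constants in the comparison of moments of a norm of a symmetric log-concave vector?

The localization method behind (2) and (3) does not preserve the symmetry of $\mu$. To my knowledge, (2) and (3) have remained the best general bounds even for symmetric $\mu$. More is known in special cases.

* **Dimension one.** The best moment constants are those of the exponential law, by Barlow, Marshall and Proschan [3]. See Murawski [18] for non-symmetric variables.
* **Gaussian measures.** The S-inequality of Latała and Oleszkiewicz [15] shows that strips are extremal.
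* **The product exponential measure $2^{-n}e^{-\sum|x_i|}dx$.** Nayar and Tkocz [19, 20] obtained the exponent $t$ for *ideals*, that is, unions of centered coordinate boxes.
* **The infinitesimal form.** Tsuji [22] studied the inequality corresponding to an exponent $1+\kappa(t-1)/2$ as $t\downarrow1$. He records $\kappa=1$ for all log-concave measures, and $\kappa=2$ for the Gaussian measure and for symmetric log-concave measures on the line.

For general norms and log-concave measures, moments of order greater than $-1$ were known to be comparable [5, 14, 11], but without the optimal constants.

For a non-symmetric convex set $K$, the results of [4, 9, 21] control $K+\frac{t-1}2(K-K)$ rather than a dilate of $K$. Converting this through the inclusion $-K\subset nK$, valid after a translation, gives only the exponent $1+\frac{t-1}{n+1}$.

### 1.2 New results

For a probability measure $\mu$, define the depth of the origin and the concentration function by
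$$d_\mu=\inf_{|\theta|=1}\mu\{x:\langle x,\theta\rangle\ge0\},\qquad Q(K)=\sup_{v\in\mathbb R^n}\mu(v+K).$$

**Theorem 1.** *Let $\mu$ be an absolutely continuous $s$-concave probability measure on $\mathbb R^n$. Let $K$ be a nonempty closed convex set and let $t>1$.*

*(a) If $\mu$ is even, $K$ is symmetric and $\mu(tK)<1$, then*
$$1-\mu(K)\ge M_s^{1/t}\bigl(1-\mu(tK),\,1\bigr).$$

*(b) If $d_\mu>0$ and $\mu(tK)<1$, then*
$$1-\mu(K)\ge M_s^{1/t}\bigl(1-\mu(tK),\,d_\mu\bigr).$$

*(c) If $Q(tK)<1$, then*
$$1-Q(K)\ge M_s^{1/t}\bigl(1-Q(tK),\,1\bigr).$$

Grünbaum's inequality states that $d_\mu\ge1/e$ for every centered log-concave $\mu$ (see [17]). So for log-concave $\mu$ and $t\ge1$, Theorem 1 gives
$$1-\mu(tK)\le\bigl(1-\mu(K)\bigr)^t\qquad(\mu\text{ even},\ K\text{ symmetric}), \tag{4}$$
$$e\bigl(1-\mu(tK)\bigr)\le\bigl[e\bigl(1-\mu(K)\bigr)\bigr]^t\qquad(\mu\text{ centered, any }K), \tag{5}$$
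$$1-Q(tK)\le\bigl(1-Q(K)\bigr)^t\qquad(\text{any }\mu,\text{ any }K). \tag{6}$$

An $s$-concave probability measure has a density on the affine hull of its support [6]. For even or centered $\mu$ this hull is a linear subspace. Restricting to it shows that (a), (4) and (5) hold without the assumption of absolute continuity.

**Sharpness.** Let $Z_s$ be a positive random variable with
$$\mathbb P(Z_s>r)=(1-sr)_+^{1/s},\qquad \mathbb P(Z_0>r)=e^{-r}.$$
For $s\le1/n$, let $\sigma_{s,n}$ be the probability measure with density proportional to $(1-s\sum|x_i|)^{1/s-n}$ on $\{s\sum|x_i|<1\}$. For $s=0$ this means the product exponential measure. By Borell's characterization [6], $\sigma_{s,n}$ is $s$-concave. Integrating out $x_2,\dots,x_n$ shows that $|x_1|$ has the law of $Z_s$.

Thus (a) and (c) are equalities for $\sigma_{s,n}$ and the strips $\{|x_1|\le r\}$. In particular, **the product exponential measure satisfies the S-inequality for all symmetric closed convex sets**: among such sets of given measure, coordinate strips have the dilates of least measure.

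Inequality (5) is an equality when $x_1$ has the law of $Z_0-1$ and $K=\{x_1\le r\}$ with $r\ge0$.

Next we state the moment inequalities. A random vector in a separable Banach space is called $s$-concave if all its finite-dimensional continuous linear images are. Put $p_s=\infty$ for $s\ge0$ and $p_s=-1/s$ for $s<0$.

**Theorem 2.** *(a) Let $X$ be a symmetric $s$-concave vector in a separable Banach space. Let $R=\|X\|$ for a continuous seminorm, and assume $R$ is not almost surely zero. Then*
$$\|R\|_p\le\frac{\|Z_s\|_p}{\|Z_s\|_q}\,\|R\|_q\qquad(-1<q<p<p_s).$$
*In particular, if $X$ is symmetric and log-concave, then*
$$\|R\|_p\le\frac{\Gamma(p+1)^{1/p}}{\Gamma(q+1)^{1/q}}\,\|R\|_q. \tag{7}$$
*In this case also $\mathbb P(R\le\varepsilon\,\mathbb ER)\le\varepsilon$ for all $\varepsilon>0$.*

*(b) Let $X$ be a centered log-concave vector in $\mathbb R^n$. Let $f:\mathbb R^n\to[0,\infty)$ be convex and positively $1$-homogeneous, but not necessarily even. Then*
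$$\|f(X)\|_p\le\frac{(\Gamma(p+1)/e)^{1/p}}{(\Gamma(q+1)/e)^{1/q}}\,\|f(X)\|_q\qquad(0<q<p).$$

*All the constants are optimal.*

For example, (7) gives $\mathbb E\|X\|^2\le2(\mathbb E\|X\|)^2$. This fails for the non-symmetric log-concave variable $X=Z_0-\log2$, which has $\mathbb E|X|=\log2$ and $\mathbb EX^2>1$. So (7) cannot follow from (2) or from any other bound valid for all log-concave laws.

Both theorems come from the following inequality and its proof.

**Theorem 3 (Brunn–Minkowski outside a convex set).** *Let $\mu$ be an absolutely continuous $s$-concave measure on $\mathbb R^n$, and let $0<\lambda<1$. Let $A,B$ be compact sets of positive measure, and let $C$ be a nonempty closed convex set disjoint from $\lambda A$. Then*
$$\mu\bigl((\lambda A+(1-\lambda)B)\setminus C\bigr)\ge M_s^\lambda(\mu(A),d)$$
*in each of the following cases:*

*(i) $\mu$ is even, $A,B,C$ are symmetric, and $d=\mu(B)$;*

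*(ii) $d=\inf_{|\theta|=1}\mu\{x\in B:\langle x,\theta\rangle\ge0\}$, and this number is positive.*

In case (i), deleting $C$ costs nothing in (1).

For Lebesgue measure and a small ball $B$, case (ii) recovers the relative isoperimetric inequality of Choe, Ghomi and Ritoré [7], in terms of Minkowski content. Capillary and anisotropic forms of that inequality are treated in [10, 23]. I claim no novelty for those isoperimetric statements.

### 1.3 An entropy view of the proof

Inequality (4) can be viewed through the idea of Nayar and Tkocz [20] that a sharp dilation inequality is an entropy inequality for monotone functions. The derivative of the measure under dilation is a linear functional, entropy is a convex functional, and the two agree on the extremal indicators. For the exponential measure on $\mathbb R_+$, their Lemma 1 reads
$$\operatorname{Ent}(g)\le\int_0^\infty(x-1)g(x)e^{-x}dx=\int_0^\infty xg'(x)e^{-x}dx \tag{8}$$
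for bounded nondecreasing $g\ge0$.

To see how (8) might generalize, suppose $T$ transports the probability measure $g\mu$ to a log-concave $\mu$, and that its differential has positive eigenvalues. The computation of Cordero-Erausquin [8] formally gives
$$\operatorname{Ent}_\mu(g)\le\int\langle\nabla g,\,x-T(x)\rangle\,d\mu.$$
So (8) should persist whenever $g$ is *monotone along $T$*, meaning $\langle\nabla g,T\rangle\ge0$.

For ideals, the coordinates supply this monotonicity. For a general convex set we have to create it. We cut the complement into cells, one for each facet, and match each cell with a piece of the measure that points outward through that facet. Section 6 proves the resulting extension of (8) to all even log-concave measures.

This discussion is only motivation. The proofs use finite partitions and no transport maps. Summing over pieces of proportional measure goes back to Hadwiger and Ohmann [12]. Our use of two partitions with common normals is a discrete form of the addition of gradient maps by Alesker, Dar and Milman [1].

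## 2. Power cells

Fix distinct unit vectors $y_1,\dots,y_N\in\mathbb R^n$ and put $y_0=0$. For $b\in\mathbb R^N$ put $b_0=0$ and define, for $0\le i\le N$,
$$P_i(b)=\{x:\ \langle x,y_i\rangle-b_i>\langle x,y_j\rangle-b_j\ \text{ for all }j\in\{0,\dots,N\}\setminus\{i\}\}.$$
The following properties are immediate from the definition.

**(P1)** The sets $P_0(b),\dots,P_N(b)$ are open, convex and pairwise disjoint. They cover $\mathbb R^n$ up to finitely many hyperplanes. By dominated convergence, $b\mapsto\int_{P_i(b)}h\,dx$ is continuous for every $h\in L^1(\mathbb R^n)$.

**(P2)** We have $P_0(b)=\{x:\langle x,y_i\rangle<b_i\text{ for all }i\ge1\}$. For $i\ge1$ we have $P_i(b)\subset\{x:\langle x,y_i\rangle>b_i\}$.

**(P3)** For $0<\lambda<1$ we have $\lambda P_i(a)+(1-\lambda)P_i(b)\subset P_i(\lambda a+(1-\lambda)b)$.

For constant masses, the existence statement in the next lemma is the theorem of Aurenhammer, Hoffmann and Aronov [2]. We also need masses that depend on $b$, so we give a proof.

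**Lemma 4.** *Let $\eta$ be a finite, absolutely continuous, compactly supported measure, and let $0<m<\eta(\mathbb R^n)$. Let $\beta:\mathbb R^N\to[0,\infty)^N$ be continuous with $\sum_i\beta_i\equiv m$. Then there is $b\in\mathbb R^N$ with*
$$\eta(P_i(b))=\beta_i(b)\qquad(1\le i\le N).$$
*Suppose in addition that $\eta$ is even, that $y_{i^*}=-y_i$ for an involution $i\mapsto i^*$ of $\{1,\dots,N\}$, and that $\beta$ is constant with $\beta_{i^*}=\beta_i$. Then $b$ can be chosen with all $b_i>0$.*

*Proof.* Choose $L$ such that $|x|<L$ on the support of $\eta$. Let $\pi$ be the nearest-point projection of $\mathbb R$ onto $[-L,L]$, and set
$$e_i(b)=\eta(P_i(b))-\beta_i(b),\qquad G(b)_i=\pi\bigl(b_i+e_i(b)\bigr).$$
By (P1), $G$ is a continuous self-map of $[-L,L]^N$. By Brouwer's theorem it has a fixed point $b$.

If $e_i(b)>0$, the fixed-point equation forces $b_i=L$. Then $\eta(P_i(b))=0$ by (P2), which contradicts $e_i(b)>0$. Hence $e_i(b)\le0$ for all $i$, and so
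$$\eta(P_0(b))\ge\eta(\mathbb R^n)-m>0.$$
If $e_i(b)<0$, the fixed-point equation forces $b_i=-L$. Then $\eta(P_0(b))=0$ by (P2), again a contradiction. Thus $e_i(b)=0$ for all $i$.

Now make the additional assumptions. If $b_{i^*}=b_i$ for all $i$, then $P_{i^*}(b)=-P_i(b)$. So $G$ preserves the compact convex set of such $b$ in $[-L,L]^N$, and we may take the fixed point there. The set $P_0(b)$ is then nonempty, symmetric and convex, so it contains $0$. By (P2), all $b_i>0$. ∎

**Lemma 5.** *Let $\mu$ be $s$-concave, let $A,B$ be $\sigma$-compact, let $0<\lambda<1$, and let $a,b\in\mathbb R^N$. Suppose that*
$$\mu(A\cap P_i(a))=\alpha w_i,\qquad \mu(B\cap P_i(b))=mw_i\qquad(1\le i\le N),$$
*where $0<\alpha,m<\infty$, $w_i\ge0$ and $\sum_i w_i=1$. Let $C$ be a closed set such that*
$$\langle x,y_i\rangle\le\lambda a_i+(1-\lambda)b_i\qquad(x\in C,\ 1\le i\le N). \tag{9}$$
*Then $\mu\bigl((\lambda A+(1-\lambda)B)\setminus C\bigr)\ge M_s^\lambda(\alpha,m)$.*

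*Proof.* For each $i$ with $w_i>0$, consider the $\sigma$-compact set
$$D_i=\lambda\bigl(A\cap P_i(a)\bigr)+(1-\lambda)\bigl(B\cap P_i(b)\bigr).$$
By (P3), $D_i\subset P_i(\lambda a+(1-\lambda)b)$. Hence the $D_i$ are pairwise disjoint by (P1), and they miss $C$ by (P2) and (9). By (1) and the homogeneity of $M_s^\lambda$,
$$\sum_{w_i>0}\mu(D_i)\ge\sum_{w_i>0}M_s^\lambda(\alpha w_i,mw_i)=M_s^\lambda(\alpha,m).\qquad∎$$

## 3. Proof of Theorem 3

Let $h_C(y)=\sup_{x\in C}\langle x,y\rangle$. For every $x\in A$, strict separation gives a unit vector $y$ with $\lambda\langle x,y\rangle>h_C(y)$. By compactness, finitely many distinct such vectors $y_1,\dots,y_N$ serve for all $x\in A$. In case (i) we enlarge the list so that it is closed under $y\mapsto-y$; note that then $h_C(-y)=h_C(y)$.

Put $a_i=h_C(y_i)/\lambda$, which is finite. By (P2), $A\cap P_0(a)=\emptyset$. So by (P1) the numbers
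$$w_i=\frac{\mu(A\cap P_i(a))}{\mu(A)}\qquad(1\le i\le N)$$
sum to $1$.

Fix $0<m<d$, and let $\eta$ be the restriction of $\mu$ to $B$. Since $d\le\mu(B)$, Lemma 4 gives $b$ with $\eta(P_i(b))=mw_i$ for $1\le i\le N$. We claim that $b$ can be taken with all $b_i>0$.

In case (i) we have $a_{i^*}=a_i$, and therefore $w_{i^*}=w_i$. The claim is then the last part of Lemma 4.

In case (ii), the half-space $\{\langle x,y_i\rangle\ge b_i\}$ is disjoint from $P_0(b)$, so its $\eta$-measure is at most $m$. If $b_i\le0$, its $\eta$-measure would be at least $d>m$. Hence $b_i>0$.

Consequently, for $x\in C$,
$$\langle x,y_i\rangle\le\lambda a_i\le\lambda a_i+(1-\lambda)b_i.$$
Lemma 5 gives $\mu((\lambda A+(1-\lambda)B)\setminus C)\ge M_s^\lambda(\mu(A),m)$. Let $m\uparrow d$. ∎

## 4. Proof of Theorem 1

Throughout this section $\lambda=1/t$.

**Parts (a) and (b).** For large $k$, apply Theorem 3 with $C=K$ and
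$$B_k=\{x:|x|\le k\},\qquad A_k=\{x\in B_k:\operatorname{dist}(x,tK)\ge1/k\}.$$
The set $\lambda A_k$ misses $K$, and $\mu(A_k)\uparrow1-\mu(tK)>0$. The left side in Theorem 3 is at most $1-\mu(K)$.

For (a), use case (i), where $d=\mu(B_k)\to1$. For (b), use case (ii), where
$$d_\mu-\mu(\mathbb R^n\setminus B_k)\le d\le d_\mu.$$
Letting $k\to\infty$ proves both parts.

**Part (c).** Put $\delta=1-Q(tK)>0$. Translating $K$ does not change $\delta$, so it is enough to prove
$$1-\mu(K)\ge M_s^\lambda(\delta,1). \tag{10}$$

First let $K=\{x:\langle x,y_i\rangle\le k_i,\ 1\le i\le N\}$ be a polytope, with distinct unit vectors $y_i$. Fix a closed ball $B$ of positive measure and a number $0<m<\mu(B)$. For $b\in\mathbb R^N$ define
$$c(b)=\frac1{\mu(B)-m}\int_{B\cap P_0(b)}x\,d\mu(x),\qquad a_i(b)=tk_i-(t-1)\langle c(b),y_i\rangle.$$
Up to a null set, $P_0(a(b))$ is the translate $tK-(t-1)c(b)$. Therefore
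$$\alpha(b):=\sum_{i=1}^N\mu\bigl(P_i(a(b))\bigr)\ge\delta.$$
The functions $w_i(b)=\mu(P_i(a(b)))/\alpha(b)$ are continuous by (P1), and they sum to $1$. Lemma 4 gives $b$ with
$$\mu(B\cap P_i(b))=m\,w_i(b)\qquad(1\le i\le N).$$

For this $b$ we have $\mu(B\cap P_0(b))=\mu(B)-m$. So $c(b)$ is the barycenter of $\mu$ restricted to $B\cap P_0(b)$, and (P2) gives $\langle c(b),y_i\rangle\le b_i$. Hence
$$\lambda a_i(b)+(1-\lambda)b_i=k_i+(1-\lambda)\bigl(b_i-\langle c(b),y_i\rangle\bigr)\ge k_i.$$
Lemma 5, with $A=\mathbb R^n$ and $C=K$, now yields
$$1-\mu(K)\ge M_s^\lambda(\alpha(b),m)\ge M_s^\lambda(\delta,m).$$
Letting $m\uparrow\mu(B)$ and then $B\uparrow\mathbb R^n$ proves (10) for polytopes.

If $K$ is compact, take polytopes $K_j$ decreasing to $K$. The Lebesgue measure of $tK_j\setminus tK$ tends to zero. Since $\mu$ has an integrable density, $\sup_v\mu(v+(tK_j\setminus tK))\to0$. Thus $Q(tK_j)\to Q(tK)$, and (10) passes to the limit.

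For general $K$, apply the compact case to $K\cap B_k$, use $Q(t(K\cap B_k))\le Q(tK)$, and let $k\to\infty$. ∎

## 5. Proof of Theorem 2

Once Theorem 1 is available, the argument is the classical single-crossing method of reliability theory [3, 13].

**Part (a).** Put $S(r)=\mathbb P(R>r)$ and $I=\{r>0:S(r)>0\}$. Then $I$ is a nonempty interval with left endpoint $0$. For $0<u\le1$ let
$$\Lambda(u)=\int_u^1v^{s-1}\,dv.$$
This function is strictly decreasing. It satisfies $\Lambda(u)\ge1-u$ and $\Lambda(M_s^\lambda(u,1))=\lambda\Lambda(u)$.

*Step 1: the function $r\mapsto\Lambda(S(r))/r$ is nondecreasing on $I$.*

By separability and the Hahn–Banach theorem, $\|x\|=\sup_j|\ell_j(x)|$ for a sequence of continuous linear functionals $\ell_j$. Let $t>1$ and $tr\in I$. For large $k$, apply Theorem 1(a), which does not require a density, to the law of $(\ell_1(X),\dots,\ell_k(X))$ and the cube $[-r,r]^k$. For every $\rho>0$ we have $\mathbb P(\max_{j\le k}|\ell_j(X)|>\rho)\uparrow S(\rho)$. In the limit,
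$$S(r)\ge M_s^{1/t}(S(tr),1).$$
Applying $\Lambda$ gives $\Lambda(S(r))\le\Lambda(S(tr))/t$, as claimed.

In particular $1-S(r)=O(r)$ as $r\downarrow0$. So $R>0$ almost surely, and $\mathbb ER^u<\infty$ for $-1<u<0$.

*Step 2: single crossing.*

For $c>0$ put $S_c(r)=\mathbb P(cZ_s>r)$. For $r\in I$,
$$S(r)>S_c(r)\iff\Lambda(S(r))<r/c.$$
Indeed, if $S_c(r)>0$, then $\Lambda(S_c(r))=r/c$. If $S_c(r)=0$, then $s>0$ and $r/c\ge1/s>\Lambda(S(r))$, so both sides hold.

By Step 1 there is therefore $r_0\in[0,\infty]$ such that $S>S_c$ on $(0,r_0)$ and $S\le S_c$ on $(r_0,\infty)$.

Choose $r$ with $S(r)<1$, and then $c$ so large that $S_c(r)\ge S(r)$. For this $c$ we have $r_0\le r$. Hence $\mathbb ER^u<\infty$ for $0<u<p_s$.

*Step 3: comparison of moments.*

By continuity of $u\mapsto\|R\|_u$ and $u\mapsto\|Z_s\|_u$, we may assume $p,q\ne0$. For nonzero $u\in(-1,p_s)$, Fubini's theorem gives
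$$J(u):=\frac{\mathbb ER^u-\mathbb E(cZ_s)^u}{u}=\int_0^\infty r^{u-1}\bigl(S(r)-S_c(r)\bigr)\,dr.$$
Take $c=\|R\|_q/\|Z_s\|_q$, so that $J(q)=0$, and let $r_0$ be the corresponding crossing point.

If $r_0\in\{0,\infty\}$, then $S-S_c$ has constant sign. It then vanishes almost everywhere, so $J(p)=0$. Otherwise,
$$J(p)=J(p)-r_0^{p-q}J(q)=\int_0^\infty\bigl(r^{p-q}-r_0^{p-q}\bigr)r^{q-1}\bigl(S(r)-S_c(r)\bigr)\,dr\le0.$$
For either sign of $p$, the inequality $J(p)\le0$ means $\|R\|_p\le c\|Z_s\|_p$. This is the claim. Inequality (7) follows from $\mathbb EZ_0^p=\Gamma(p+1)$.

*Step 4: small balls.*

Let $s=0$ and $r>0$, and put $u=S(r)$. If $0<u<1$, Step 1 gives $S(tr)\le u^t$ for $t\ge1$. Hence
$$\mathbb ER\le r+r\int_1^\infty u^t\,dt=r\Bigl(1+\frac u{\log(1/u)}\Bigr)\le\frac r{1-u}.$$
Thus $\mathbb P(R\le r)\le r/\mathbb ER$. This is also clear when $u\in\{0,1\}$.

**Part (b).** We may assume that $R=f(X)$ is not almost surely zero. It has all positive moments, since $f(x)\le C|x|$ for some constant $C$ and $X$ is log-concave.

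Apply (5) to $K=\{f\le r\}$. With $S(r)=\mathbb P(R>r)$, this shows that $-\log(eS(r))/r$ is nondecreasing where $S>0$. Put $Y=(Z_0-1)_+$ and
$$S_c(r)=\mathbb P(cY>r)=e^{-1-r/c}.$$
Where $S>0$, we have $S(r)>S_c(r)$ exactly when $-\log(eS(r))/r<1/c$. So $S-S_c$ has the sign pattern of Step 2. For $0<q<p$, Step 3 applies with $Y$ in place of $Z_s$. Since $\mathbb EY^p=\Gamma(p+1)/e$, this proves (b).

**Optimality.** Equality holds in the moment bound of (a) for the symmetric real variable $X$ with $|X|=Z_s$. For $s=0$ this variable has $\mathbb P(R\le\varepsilon\,\mathbb ER)=1-e^{-\varepsilon}$, so the constant $1$ in the small-ball bound cannot be lowered. Equality holds in (b) for $X=Z_0-1$ and $f(x)=x_+$. ∎

For $s=1/n$ we have $\mathbb E(Z_s/n)^p=\binom{n+p}{n}^{-1}$. So Theorem 2 contains a sharp statement in each fixed dimension. For every symmetric convex body $D\subset\mathbb R^n$ and every nonzero seminorm, the function
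$$p\longmapsto\left(\binom{n+p}{n}\frac1{\operatorname{vol}(D)}\int_D\|x\|^p\,dx\right)^{1/p}$$
is nonincreasing on $(-1,\infty)$. It is constant for the cross-polytope and the seminorm $|x_1|$.

## 6. The entropy inequality

Finally we extend the Nayar–Tkocz inequality (8). For general log-concave measures, Tsuji [22] obtained the following bound with a factor $2$ on the right.

**Corollary 6.** *Let $\mu$ be an even log-concave probability measure on $\mathbb R^n$. Let $g\ge0$ be an even, bounded, Lipschitz function of class $C^1$ with convex sublevel sets. Then*
$$\operatorname{Ent}_\mu(g):=\int g\log g\,d\mu-\Bigl(\int g\,d\mu\Bigr)\log\int g\,d\mu\ \le\ \int\langle x,\nabla g(x)\rangle\,d\mu(x).$$
*The constant $1$ is optimal in every dimension.*

*Proof.* The case $\int g\,d\mu=0$ is trivial, because $\nabla g=0$ wherever $g=0$. By homogeneity we may then assume $\int g\,d\mu=1$.

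Put $u_r=\mu\{g>r\}$. By Fubini's theorem and Jensen's inequality,
$$\operatorname{Ent}_\mu(g)=\int_0^\infty\!\!\int_{\{g>r\}}\log g\,d\mu\,dr\le\int_0^\infty u_r\log\frac1{u_r}\,dr.$$
This is the reduction to indicators used in [20].

Let $t>1$. Applying (4) to $\{g\le r\}$ gives $\mu\{x:g(x/t)>r\}\le u_r^t$; this is trivial if the sublevel set is empty. Hence
$$\int\frac{g(x)-g(x/t)}{t-1}\,d\mu(x)\ge\int_0^\infty\frac{u_r-u_r^t}{t-1}\,dr.$$
Let $t\downarrow1$. The left side tends to $\int\langle x,\nabla g\rangle\,d\mu$ by dominated convergence. By Fatou's lemma, the lower limit of the right side is at least $\int_0^\infty u_r\log(1/u_r)\,dr$. This proves the inequality.

For optimality, take $\mu=\sigma_{0,n}$ and smooth nondecreasing functions of $|x_1|$ approximating $\mathbf 1_{\{|x_1|>r\}}$, with $r>0$. Both sides tend to $re^{-r}$. ∎
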